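\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{setup*}{Setup}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
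\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}

\title[Point counts of spaces of smooth hypersurfaces]{Smooth hypersurfaces of large degree do not have polynomial point count}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for each $n\geq 2$ and all sufficiently large $d$, the number of smooth hypersurfaces of degree $d$ in $\PP^n$ over $\F_q$ is not a polynomial in $q$. In particular this holds for smooth plane curves of large degree. We identify the largest non-polynomial term of the count as a trace of Frobenius on cusp forms of weight about $3d/2$, and deduce that the moduli space of smooth hypersurfaces has cohomology of odd weight. The proof expands an inclusion--exclusion over singular points as a sum over curves of bounded degree. The contribution of a reducible curve is then estimated one component at a time, using ray class $L$-functions.
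\end{abstract}

\tableofcontents

\section{Introduction}

The number of $\F_q$-points of a moduli space reflects its cohomology, and in small cases this number tends to be a polynomial in $q$. One of the oldest families of examples is the following.

\begin{setup*}
Fix $n\geq 2$. Let $S_d$ be the space of forms of degree $d$ in $n+1$ variables, and let $U_{n,d}\subset S_d$ be the open set of forms which define a smooth hypersurface in $\PP^n$. Put
\[
\pi_{n,d}(q):=\frac{\#U_{n,d}(\F_q)}{\#S_d(\F_q)}.
\]
\end{setup*}

The cohomology of $U_{n,d}$ is of Tate type for quadrics, for plane curves of degree at most five, and for cubic surfaces \cite{Vas,Gor}. It is also of Tate type in the stable range \cite{Tom}, and the limit of $\pi_{n,d}(q)$ as $d\to\infty$ is the Laurent polynomial $\prod_{i=1}^{n+1}(1-q^{-i})$ \cite{Poo}. This raises the question of whether $\#U_{n,d}(\F_q)$ is always a polynomial in $q$. To our knowledge, no pair $(n,d)$ with a negative answer was known. In this paper we show that in every dimension the answer is negative for all but finitely many $d$.

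\subsection{Calculations and applications}

\subsubsection{Failure of polynomiality}

\begin{thmA}
For each $n\geq 2$ there is an integer $d_0(n)$ with the following property. If $d\geq d_0(n)$ and $q_0$ is an odd prime power, then no rational function of $q$ agrees with $\#U_{n,d}(\F_q)$ at all sufficiently large powers $q$ of $q_0$.
\end{thmA}

The number of smooth hypersurfaces is $\#U_{n,d}(\F_q)/(q-1)$, and the weighted number of points of the moduli stack $[U_{n,d}/\mathrm{GL}_{n+1}]$ is $\#U_{n,d}(\F_q)/\#\mathrm{GL}_{n+1}(\F_q)$. So neither of these is a polynomial.

\subsubsection{The largest non-polynomial term}
We deduce Theorem A from an estimate in which $d$ is fixed and $q$ grows.

\begin{notn}
Let $w$ be even and let $q=p^r$ be odd. Put $\tau_w(q)=\sum_\gamma\gamma^r$, where $\gamma$ runs over the roots of the polynomials $X^2-a_pX+p^{w-1}$ and $a_p$ runs over the eigenvalues of the Hecke operator $T_p$ on cusp forms of weight $w$ for $\mathrm{SL}_2(\Z)$. Define $\tau^{(2)}_w(q)$ in the same way for $\Gamma_0(2)$. By Deligne's theorem, $|\gamma|=p^{(w-1)/2}$ for every $\gamma$.
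\end{notn}

\begin{thmB}
Let $n\geq2$ and $d\geq d_0(n)$, and put $k=\lceil 3d/2\rceil$. Define $\Lambda(q)$ and $\lambda\in\frac12+\Z$ by Table \ref{tab}. Then for odd $q$,
\[
\pi_{n,d}(q)=\prod_{i=1}^{n+1}(1-q^{-i})+q^{3n+2-(n+1)k}\left(\Lambda(q)+O_{n,d}(q^{\lambda-1})\right).
\]
\end{thmB}

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
$d \bmod 4$ & $\Lambda(q)$ & $\lambda$\\ \hline
$0$ & $q^{2-n}\,\tau_{k+2}(q)$ & $(k+5)/2-n$\\ \hline
$1$, with $n=2$ & $-q^2\,\tau_k(q)$ & $(k+3)/2$\\ \hline
$1$, with $n\geq3$ & $-q^2\,\tau_k(q)-q\,\tau_{k+2}(q)$ & $(k+3)/2$\\ \hline
$2$ & $q\,\tau_{k+1}(q)+q\,\tau^{(2)}_{k+1}(q)$ & $(k+2)/2$\\ \hline
$3$ & $q^2\,\tau_{k+1}(q)$ & $(k+4)/2$\\ \hline
\end{tabular}
\medskip
\caption{The modular term. In each row, $\pm\Lambda(q)$ is a sum of numbers of absolute value $q^\lambda$.}
\label{tab}
\end{table}

\begin{exmp}
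For plane curves of large degree $d\equiv 3 \pmod 4$, we get
\[
\pi_{2,d}(q)=(1-q^{-1})(1-q^{-2})(1-q^{-3})+q^{10-3k}\,\tau_{k+1}(q)+O_d(q^{9-5k/2}).
\]
\end{exmp}

\subsubsection{Cohomology of odd weight}
Recall that the virtual Poincar\'e polynomial of a complex variety records the Euler characteristics of the weight-graded pieces of its compactly supported cohomology.

\begin{corC}
For $d\geq d_0(n)$, the virtual Poincar\'e polynomials of $U_{n,d}$ and of $[U_{n,d}/\mathrm{GL}_{n+1}]$ over $\C$ have nonzero terms of odd degree. Hence neither space has rational cohomology of Hodge--Tate type, and the class of $U_{n,d}$ in the Grothendieck ring of varieties is not a polynomial in the class of $\mathbb A^1$.
\end{corC}

\subsection{Contributions of curves}
Inclusion--exclusion writes $\pi_{n,d}(q)$ as a signed sum over finite sets of singular points. If such points always imposed independent conditions, the sum would be $\prod(1-q^{-i})$. Among $O(d)$ points, every dependence is accounted for by a curve of bounded degree. M\"obius inversion over the components of this curve attaches a correction term $G_C$ to each reduced curve $C\subset\PP^n$; see Definition \ref{def:G}. Curves of degree at most two contribute nothing. Smooth plane cubics contribute terms of size about $q^{-(3n/2+3/4)d}$. All other curves contribute at most about $q^{-(3n/2+1)d}$.

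\subsection{Calculation techniques}
Two features of the problem prevent us from simply estimating dimensions.

\subsubsection{Cancellation}
The sets of points on a cubic that occur in the sum have total weight about $q^{-3nd/2}$ before signs are taken into account. This is much larger than the term we want to detect. To remove singular and reducible cubics, we show that the number of conditions imposed by points on a curve depends only on their divisor classes. The signed sums then become coefficients of reciprocals of $L$-functions.

\subsubsection{Curves of singular points}
Once a line carries more than $d$ of the points, further points on it impose no new conditions, and the unsigned sum becomes very large. We treat such components separately, both in the truncation of the sieve and in the terms $G_C$.

\subsection{Related work}

\subsubsection{Sieves for smooth hypersurfaces}
Poonen \cite{Poo} computed the limit of $\pi_{n,d}(q)$ for fixed $q$, and Bucur and Kedlaya \cite{BK} gave an explicit rate. Vakil and Wood \cite{VW} proved the analogue in the Grothendieck ring by a truncated inclusion--exclusion, of the kind used in \S\ref{sec:sieve}.

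The closest earlier work is that of Banerjee \cite{Ban}. Two ideas used here are due to him: that Cayley--Bacharach sets of size $O(d)$ lie on curves of bounded degree, and that the first correction to the stable answer comes from plane cubics and involves the cohomology of $\mathcal M_{1,1}$. He writes the motivic error as a term coming from smooth plane cubics plus a remainder of dimension at most $-(3n/2+\epsilon)d$, for some $\epsilon>0$, and he studies the top weight part of the cubic term when $d\equiv1\pmod 4$ \cite[\S1.3]{Ban}. That statement does not decide polynomiality. Because of cancellation, the cubic term dominates such a remainder only when $\epsilon>3/4$. Our main estimate gives $\epsilon=1$ for point counts, up to a bounded power of $q$. We do not use the results of \cite{Ban} in our proofs.

\subsubsection{Moduli of curves}
Canning, Larson, Payne and Willwacher \cite{CLPW} proved that $\mathcal M_g$ has polynomial point count exactly when $g\leq 8$, and Payne and Willwacher \cite{PW} treat curves with marked points. They too detect non-polynomiality through a nonzero Euler characteristic in odd weight. They work in low weight, using the boundary of $\overline{\mathcal M}_{g,n}$. We work in the highest odd weight that contributes to the count.

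\subsection{Future directions}
Our result is not a complete classification. We have not made $d_0(n)$ explicit, and the argument says nothing about plane sextics, or about cubic hypersurfaces of large dimension. It would be interesting to know whether only finitely many pairs with $n\geq2$ and $d\geq3$ have polynomial point count.

\subsection{Outline of the paper}
In \S\ref{sec:conditions} we count the conditions imposed by singular points. In \S\ref{sec:sieve} we truncate the sieve and expand it over curves. In \S\ref{sec:other} we bound the contributions of all curves other than smooth plane cubics. In \S\ref{sec:cubics} we evaluate the remaining terms and prove Theorems A and B and Corollary C. Appendix \ref{app} states the standard facts that we use.

\section{Conditions imposed by singular points}\label{sec:conditions}

From now on $n$ is fixed. A quantity is \emph{bounded} if it is bounded in terms of $n$ alone, and $c$ denotes a bounded constant which may change from line to line. We assume that $d$ is sufficiently large in terms of $n$, and set
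\[
Q=q^{n+1},\qquad \kappa=\tfrac32 n+1,\qquad K=\lceil\kappa d\rceil,\qquad t=\lfloor (d-1)/2\rfloor .
\]
We write $A\lesssim B$ if $|A|\leq M q^{c}B$, where $M$ depends only on $n$ and $d$. Thus the factor in front may depend on $d$, but the extra power of $q$ may not. We call $A$ \emph{negligible} if $A\lesssim q^{-\kappa d}$. Note that $\kappa\leq 2n$, so that
\begin{equation}\label{eq:overfull}
q^{K/2-3nd}\ \text{ is negligible.}
\end{equation}

The ground field is $\F_q$ or $\overline\F_q$. A \emph{curve} is a reduced closed subscheme of $\PP^n$ of pure dimension one, possibly empty. Its \emph{components} are its irreducible components over the ground field. A \emph{finite set} $Z$ is a reduced finite subscheme, and $|Z|$ is its degree.

A form $f$ is \emph{singular} at $x$ if it lies in $\fm_x^2$. We write $\Sigma_f$ for the reduced locus of such points, so that $f\in U_{n,d}$ exactly when $\Sigma_f=\varnothing$. Let $r(Z)$ be the codimension in $S_d$ of the space of forms singular along $Z$. It does not change under extension of the ground field.

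\subsection{Separated points}
In this subsection we work over $\overline\F_q$. A point $x\in Z$ is \emph{separated} in $Z$ if some form of degree $t$ vanishes on $Z\smallsetminus x$ but not at $x$.

\begin{lem}\label{lem:square}
If $x$ is separated in $Z$, then $r(Z)=r(Z\smallsetminus x)+n+1$.
\end{lem}

\begin{proof}
Let $g$ be a separating form. The forms in $g^2S_{d-2t}$ are singular along $Z\smallsetminus x$, and they realize every first-order jet at $x$ because $d-2t\geq1$.
\end{proof}

Put $a=3n+3$, so that $K\leq at$, and put $s=6a$ and $e_0=s^n$.

\begin{defn}
An irreducible curve is \emph{heavy} for $Z$ if it has degree at most $e_0$ and contains at least $t/(2e_0)$ points of $Z$. We write $C(Z)$ for the union of the heavy curves.
\end{defn}

The next lemma is a crude form of Banerjee's theorem on Cayley--Bacharach sets \cite{Ban}. We prove it using the standard inequality for Hilbert functions of such sets; compare \cite{GKR}.

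\begin{lem}\label{lem:heavy}
Suppose $|Z|\leq K$. Then $C(Z)$ has degree at most $e:=4ae_0^2$, and every point of $Z\smallsetminus C(Z)$ is separated in $Z$.
\end{lem}

\begin{proof}
Two heavy curves meet in at most $e_0^2$ points. So $4ae_0$ heavy curves would together contain at least $2at-c>at$ points of $Z$. This proves the first claim.

Suppose that $x\in Z$ is not separated. Then $x$ lies in a minimal subset $Y\subset Z$ which fails to impose independent conditions on forms of degree $t$. The Hilbert function $h$ of $Y$ satisfies $h(t)=|Y|-1$, and hence $h(t+1)=|Y|$. By minimality there is a relation $\sum_{y\in Y}c_yf(y)=0$ for $f\in S_t$ with all $c_y\neq0$. The images of $S_s$ and $S_{t-s}$ in the space of functions on $Y$ are orthogonal for the nondegenerate form $\sum c_y u(y)v(y)$. Therefore
\[
h(s)\leq |Y|-h(t-s)=\sum_{i=t-s+1}^{t+1}\Delta h(i),\qquad\text{where }\Delta h(i)=h(i)-h(i-1).
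\]
The interval $[t/2,t-s]$ contains at least $t/3$ integers, so $\Delta h(i)\leq 3a$ for one of them. Now $\Delta h$ is the Hilbert function of a standard graded algebra, and by Macaulay's theorem \cite[Theorem 4.2.10]{BH} such a function does not increase after a degree $i$ in which it is at most $i$. Hence $h(s)\leq 3a(s+1)<\binom{s+2}2$.

Let $B$ be the common zero set of the forms of degree $s$ through $Y$. Its Hilbert function in degree $s$ is $h(s)$, so $\dim B\leq1$. By B\'ezout's inequality, the degrees of its irreducible components sum to at most $e_0$.

Suppose that no component of $B$ through $x$ is heavy. These components then contain fewer than $t/2$ points of $Y\smallsetminus x$, so there is a product of fewer than $t/2$ linear forms which vanishes at those points and not at $x$. Some form of degree at most $e_0$ vanishes on the other components and not at $x$. The product of the two separates $x$ in $Y$, which contradicts $c_x\neq0$.
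\end{proof}

\subsection{Points on a curve}
Let $C$ be a curve of bounded degree, with components $\Gamma_i$ of degrees $e_i$. Let $T\subset C$ be a finite set of bounded degree containing $\Sing C$. For a finite set $Y\subset C$, write
\[
Y_0=Y\cap T,\qquad Y_i=(Y\cap\Gamma_i)\smallsetminus T,\qquad j_i=|Y_i|,
\]
and define
\[
\phi_i(j)=\min\{(n+1)j,\ e_id+(n-1)j,\ ne_id\}.
\]
The three expressions give the minimum for $j\leq e_id/2$, for $e_id/2\leq j\leq e_id$, and for $j\geq e_id$, respectively.

\begin{lem}\label{lem:curve}
With this notation, the following hold.
\begin{enumerate}
\item $r(Y)\geq\sum_i\phi_i(j_i)-c$.
\item For fixed $Y_0$, the number $r(Y)$ depends only on the classes of the divisors $Y_i$ in $\Pic C$. If $j_i>e_id$, it depends on $Y_i$ only through $j_i$.
\item Suppose $j_i\leq e_id/2-c$, and let $C'$ be the union of the components other than $\Gamma_i$. Then $r(Y)=r(Y\cap C')+(n+1)|Y\smallsetminus C'|$.
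\end{enumerate}
\end{lem}

\begin{proof}
As in the Horace method \cite{Hir}, we first remove the components on which $f$ is forced to vanish. Let $B$ be the union of the components with $j_i>e_id/2$, and let $A$ be the union of the others. Write $Y_A$ and $Y_B$ for the corresponding unions of the $Y_i$. A form singular along $Y$ vanishes on $B$ by B\'ezout's theorem. So it is a section of $\cI(d)$, where we set
\[
\cI=I_{Y_0}^2\cap I_B,\qquad \cK=\cI\cap I_A\cap I_B^2,\qquad \cG=\cI/\cK .
\]
Since $I_C\cI\subset\cK$, the sheaf $\cG$ is an $\cO_C$-module. Away from $T$, it is the structure sheaf on $A$ and the conormal bundle on $B$.

Put $D=2Y_A+Y_B$. A section of $\cI(d)$ is singular along $Y$ exactly when its image lies in $H^0(\cG(d)(-D))$ and, in addition, its normal derivative vanishes at each point of $Y_A$. By (B2) the map $H^0(\cI(d))\to H^0(\cG(d))$ is surjective. The sheaf $\cN=\cK/I_A\cK$ on $A$ is the conormal bundle away from $T$. The map $H^0(\cK(d))\to H^0(\cN(d))$ is surjective by (B2), and $H^1(\cN(d)(-Y_A))=0$ by (B3), because $e_id-j_i\geq d/2$ on each component of $A$. Thus the normal derivatives along $Y_A$ can be prescribed freely without changing the image in $H^0(\cG(d))$. It follows that
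\begin{equation}\label{eq:rank}
r(Y)=\operatorname{codim}H^0(\cI(d))+h^0(\cG(d))-h^0(\cG(d)(-D))+(n-1)|Y_A| .
\end{equation}

The first term is at least $d\deg B-c$. By (B3),
\begin{align*}
h^0(\cG(d))&\geq d\deg A+(n-1)d\deg B-c,\\
h^0(\cG(d)(-D))&\leq\sum_{\Gamma_i\subset A}(e_id-2j_i)+(n-1)\sum_{\Gamma_i\subset B}\max\{e_id-j_i,0\}+c .
\end{align*}
This proves (1). The first claim of (2) is immediate from \eqref{eq:rank}. If $j_i>e_id$, then a form singular along $Y_i$ vanishes on all of $\Gamma_i$ together with its partial derivatives. This gives the second claim.

For (3), pass to $\overline\F_q$ and let $x\in Y\smallsetminus C'$. Choose a form of bounded degree $b$ which vanishes on $C'\cup(T\smallsetminus x)$ and not at $x$. By (B3), the ideal sheaf of $Y_i\cup\{x\}$ on $\Gamma_i$ has no $H^1$ after twisting by $\cO(t-b)$. By (B2), some form of degree $t-b$ therefore vanishes on $Y_i\smallsetminus x$ and not at $x$. The product separates $x$ in $Y$. Now apply Lemma \ref{lem:square} to the points of $Y\smallsetminus C'$ in turn.
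\end{proof}

\section{The sieve and its expansion over curves}\label{sec:sieve}

We now work over $\F_q$. For a finite set $Z$ with $m$ closed points, put $\mu(Z)=(-1)^m$. The zeta function of a variety $X$ satisfies
\[
\zeta_X(z)^{-1}=\prod_{x\in X\text{ closed}}(1-z^{\deg x})=\sum_{Z\subset X}\mu(Z)z^{|Z|}.
\]
For a power series $F$, we write $[F]_K$ for the sum of the coefficients of $z^j$ with $j\leq K$.

\subsection{Truncation}

\begin{prop}\label{prop:trunc}
The difference
\[
\pi_{n,d}(q)-\sum_{Z\subset\PP^n,\ |Z|\leq K}\mu(Z)q^{-r(Z)}
\]
is negligible.
\end{prop}

\begin{proof}
The difference is the mean, over $f\in S_d(\F_q)$, of
\[
R(f)=\mathbf 1_{\{\Sigma_f=\varnothing\}}-[\zeta_{\Sigma_f}^{-1}]_K .
\]
Counting all finite sets of degree at most $K$ gives $R(f)\lesssim q^{nK}$. We divide the forms into three classes.

First consider the forms for which the Hilbert function of $\Sigma_f$ in degree $t$ is at least $m=(n+1)K$. Such a form is singular at $m$ geometric points, each of which is separated from the others. These points have $nm$ parameters and impose $(n+1)m$ conditions, by Lemma \ref{lem:square}. So this class has codimension at least $m$. By (B4) it contributes $\lesssim q^{nK-m}=q^{-K}$.

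The Hilbert function in degree $t$ of a surface is at least $\binom{t+2}2$, and that of a curve of degree $\rho$ is at least $t\min\{\rho,t\}/2$, as one sees by projecting to a plane. So for every remaining form, $\Sigma_f$ is the disjoint union of a finite set $\Sigma^0$ and a curve $\Sigma^1$ of bounded degree. The size of $\Sigma^0$ is at most $d^n$.

Next consider the forms with $\deg\Sigma^1\geq3$. By the Riemann hypothesis for curves, $R(f)\lesssim q^{K/2}$. By Lemma \ref{lem:curve}(1) and (B1), the proportion of such forms is $\lesssim q^{-3nd}$. Their contribution is negligible by \eqref{eq:overfull}.

Finally suppose $\deg\Sigma^1\leq2$. If $\Sigma^1$ is nonempty, then geometrically it is a line, a conic, or a pair of lines. In each case $\zeta_{\Sigma^1}^{-1}$ is a polynomial of degree at most four which vanishes at $z=1$. Hence $\zeta_{\Sigma_f}^{-1}$ is a polynomial of degree at most $|\Sigma^0|+4$, with coefficients $\lesssim1$ and with value $\mathbf 1_{\{\Sigma_f=\varnothing\}}$ at $z=1$. So $R(f)\lesssim1$, and $R(f)=0$ unless $|\Sigma^0|\geq K-3$. By (B4), it remains to prove that the forms with at least $m=K-3$ isolated singular points have codimension at least $m-c$.

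Work over $\overline\F_q$. Let $Z$ consist of $m$ isolated singular points of $f$, and put $C=C(Z)$ and $j=|Z\cap C|$. No component of $C$ lies in $\Sigma_f$, since each contains an isolated point. So $j_i\leq e_id$ for each component, and then $\phi_i(j_i)\geq2j_i$. Lemmas \ref{lem:square}, \ref{lem:heavy} and \ref{lem:curve}(1) give
\[
r(Z)\geq 2j+(n+1)(m-j)-c .
\]
For given $j$, the pairs $(C,Z)$ depend on at most $j+n(m-j)+c$ parameters. The difference is at least $m-c$, as required.
\end{proof}

\subsection{The contribution of a curve}
For a finite set $Z$, put $w(Z)=Q^{|Z|}q^{-r(Z)}$. This equals $1$ when $Z$ imposes independent conditions. For curves $C'\subset C$, let $\varepsilon(C,C')$ be $(-1)^m$, where $m$ is the number of components of $C$ which are not components of $C'$.

\begin{defn}\label{def:G}
For a curve $C$, set
\[
w_C(Z)=\sum_{C'\subset C}\varepsilon(C,C')\,w(Z\cap C'),\qquad
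G_C(z)=\sum_{Y\subset C}\mu(Y)\,w_C(Y)\,(z/Q)^{|Y|}.
\]
Here $C'$ runs over all unions of components of $C$, including the empty one. In particular $G_\varnothing=1$.
\end{defn}

\begin{prop}\label{prop:expand}
We have
\[
\sum_{|Z|\leq K}\mu(Z)q^{-r(Z)}=\sum_{\deg C\leq e}\left[G_C(z)\,\zeta_{\PP^n\smallsetminus C}(z/Q)^{-1}\right]_K ,
\]
where $C$ runs over curves defined over $\F_q$.
\end{prop}

\begin{proof}
Let $|Z|\leq K$. The curve $C(Z)$ is Galois invariant, so it is defined over $\F_q$. By Lemmas \ref{lem:square} and \ref{lem:heavy}, $w(Z)=w(Z\cap C(Z))$.

Let $C'$ be a curve of degree at most $e$. An irreducible curve of degree at most $e_0$ which is not contained in $C'$ meets it in a bounded number of points. So the heavy curves for $Z\cap C'$ are the heavy curves for $Z$ that lie in $C'$. Therefore $w(Z\cap C')$ depends only on the components which $C'$ shares with $C(Z)$.

Consequently, for $\deg C\leq e$ we have $w_C(Z)=0$ unless $C\subset C(Z)$. M\"obius inversion on the set of components of $C(Z)$ now gives
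\[
w(Z)=\sum_{\deg C\leq e}w_C(Z).
\]
Multiply by $\mu(Z)Q^{-|Z|}$ and sum over $Z$. Since $w_C(Z)$ depends only on $Z\cap C$, the sums over $Z\cap C$ and $Z\smallsetminus C$ separate.
\end{proof}

The empty curve contributes $[\zeta_{\PP^n}(z/Q)^{-1}]_K=\prod_{i=1}^{n+1}(1-q^{-i})$.

\section{Curves other than smooth plane cubics}\label{sec:other}

\subsection{M\"obius sums in divisor classes}
Let $\Gamma$ be a component of a curve $C$ of bounded degree, and put $\Gamma^\circ=\Gamma\smallsetminus\Sing C$. For $g\in\Pic C$ and $j\geq0$, define
\[
M(g)=\sum_{Y\subset\Gamma^\circ,\ [Y]=g}\mu(Y),\qquad
m_j=\sum_{\deg g=j}M(g),\qquad
\Theta_j=\sum_{\deg g=j}|M(g)| .
\]

\begin{lem}\label{lem:mobius}
For $j\leq K$, the following hold.
\begin{enumerate}
\item $\Theta_j\lesssim q^{j/2}$.
\item If $\deg\Gamma\leq2$, then $m_j\lesssim1$.
\item If $\deg C=3$ and $C$ is not a smooth plane cubic, then $\Theta_j\lesssim1$.
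\item If $\deg C\leq2$, then $\Theta_j=0$ for $j>4$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\widetilde\Gamma$ be the normalization of $\Gamma$, and let $\ff$ be the part of the conductor of $C$ lying on $\widetilde\Gamma$. It has bounded degree, and its support is $\widetilde\Gamma\smallsetminus\Gamma^\circ$. If $u\equiv1\pmod\ff$, then the function equal to $u$ on $\Gamma$ and to $1$ on the other components is a unit of $\cO_C$ along $\Sing C$. So the class of $Y$ in $\Pic C$ is determined by its class in the ray class group $G$ of $\widetilde\Gamma$ modulo $\ff$.

The degree zero subgroup $G^0$ has order $\lesssim1$. For each character $\chi$ of $G$ of finite order,
\[
\sum_{Y\subset\Gamma^\circ}\mu(Y)\chi(Y)z^{|Y|}=L(\chi,z)^{-1}.
\]
By orthogonality of characters, it suffices to bound the coefficients of these series.

By Weil's theorem (\S\ref{app:weil}), $L(\chi,z)$ is a rational function of bounded degree with no zeros in $|z|<q^{-1/2}$. This gives (1). If $\widetilde\Gamma$ has genus zero and $\chi$ is trivial, all the zeros lie on $|z|=1$. This gives (2).

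In case (3), a general linear projection maps $C_{\overline\F_q}$ birationally onto a reduced plane cubic $\overline C$, and the conductor of $C$ divides that of $\overline C$. By adjunction, the latter has degree $2-2\gamma$ on a component of the normalization of genus $\gamma$. If $\gamma=1$, then $\overline C$ is smooth and $C\cong\overline C$. In that case $h^0(\cO_C(1))=3$ and $C$ is a smooth plane cubic, which we have excluded. So $\widetilde\Gamma$ has genus zero, and $\ff$ has degree at most two over its field of constants. By \S\ref{app:weil}, every zero of every $L(\chi,z)$ then lies on $|z|=1$. This proves (3).

In case (4), $\Gamma^\circ$ is $\PP^1$ or $\mathbb A^1$ over $\F_q$ or $\F_{q^2}$, and $\ff$ has degree at most one over the field of constants. So $G^0$ is trivial, and $\zeta_{\Gamma^\circ}^{-1}$ is a polynomial of degree at most four.
\end{proof}

\subsection{The estimate}

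\begin{prop}\label{prop:other}
Let $C$ be a nonempty curve of degree at most $e$ which is not a smooth plane cubic. Then the coefficient of $z^j$ in $G_C$ is negligible for every $j\leq K$.
\end{prop}

\begin{proof}
Take $T=\Sing C$. Fix $Y_0$ and the degrees $j_i\leq K$; the number of such choices depends only on $n$ and $d$. We must bound the sum over the sets $Y_i$ of $\mu(Y)$ times
\begin{equation}\label{eq:terms}
Q^{-|Y|}w_C(Y)=\sum_{C'\subset C}\varepsilon(C,C')\,q^{-r(Y\cap C')-(n+1)|Y\smallsetminus C'|}.
\end{equation}
Apply Lemma \ref{lem:curve} to each $C'$, with the finite set $T\cap C'$. By part (3), the terms of \eqref{eq:terms} cancel in pairs if $j_i\leq e_id/2-c$ for some $i$. So we may assume that
\[
j_i\geq e_id/2-c\quad\text{for all } i .
\]
By part (1), each term is $\lesssim\prod_iq^{-\phi_i(j_i)}$. By part (2), each term depends only on the classes in $\Pic C$ of those $Y_i$ with $j_i\leq e_id$. Hence our sum is $\lesssim\prod_i b_i$, where
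\[
b_i=\begin{cases}
\Theta_{j_i}\,q^{-\phi_i(j_i)}&\text{if }j_i\leq e_id,\\
|m_{j_i}|\,q^{-ne_id}&\text{if }j_i>e_id,
\end{cases}
\]
and $\Theta$ and $m$ are taken for the component $\Gamma_i$.

If $\deg C\leq2$, then every $b_i$ is zero by Lemma \ref{lem:mobius}(4). If $\deg C=3$, then Lemma \ref{lem:mobius}(3) gives $b_i\lesssim q^{-(n+1)e_id/2}$. The product is then $\lesssim q^{-3(n+1)d/2}$, which is negligible.

Suppose $\deg C\geq4$. The function $j/2-\phi_i(j)$ decreases for $j\leq e_id$. So Lemma \ref{lem:mobius}(1) gives
\begin{equation}\label{eq:bi}
b_i\lesssim q^{-(2n+1)e_id/4}
\end{equation}
when $j_i\leq e_id$. If $j_i>e_id$ and $e_i\leq2$, then $b_i\lesssim q^{-ne_id}$ by Lemma \ref{lem:mobius}(2), and \eqref{eq:bi} holds again. If $j_i>e_id$ and $e_i\geq3$, then $b_i\lesssim q^{K/2-3nd}$, which is negligible by \eqref{eq:overfull}. In every case $b_i\lesssim1$. So either one factor is negligible, or \eqref{eq:bi} holds for all $i$ and the product is $\lesssim q^{-(2n+1)d}$. The product is negligible in both cases.
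\end{proof}

The coefficients of $\zeta_{\PP^n\smallsetminus C}(z/Q)^{-1}$ in degrees at most $K$ are $\lesssim1$, and by (B1) the number of curves of degree at most $e$ is $\lesssim1$. Propositions \ref{prop:trunc}, \ref{prop:expand} and \ref{prop:other} therefore show that, up to a negligible error,
\begin{equation}\label{eq:reduced}
\pi_{n,d}(q)-\prod_{i=1}^{n+1}(1-q^{-i})=\sum_{E}\left[G_E(z)\,\zeta_{\PP^n\smallsetminus E}(z/Q)^{-1}\right]_K ,
\end{equation}
where $E$ runs over the smooth plane cubics in $\PP^n$ defined over $\F_q$.

\section{Smooth plane cubics}\label{sec:cubics}

\subsection{A single cubic}
A smooth plane cubic $E$ over $\F_q$ has a rational point, and we regard it as an elliptic curve. Let $\alpha$ and $\beta$ be its Frobenius eigenvalues, and put $u_j=\sum_{i=0}^j\alpha^i\beta^{j-i}$. Then
\[
\zeta_E(z)^{-1}=1-\frac{\#E(\F_q)\,z}{1-u_1z+qz^2},\qquad u_1u_j=u_{j+1}+qu_{j-1}.
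\]
For $j\geq2$ we thus have $m_j=-v_j$, where
\[
v_j:=\#E(\F_q)\,u_{j-1}=(q+1)u_{j-1}-(u_j+qu_{j-2}).
\]
A character of $\Pic E$ which is nontrivial in degree zero has $L(\chi,z)=1$. Hence $M(g)=-u_{j-1}$ for every class $g$ of degree $j\geq1$.

Let $Y\subset E$ have degree $j$. The conormal bundle of $E$ is $\cO_E(-3)\oplus\cO_E(-1)^{n-2}$, so \eqref{eq:rank} gives
\[
r(Y)=\begin{cases}
(n+1)j&\text{if }2j<3d,\\
(n+1)j-h^0(\cO_E(d)(-2Y))&\text{if }2j=3d,\\
3d+(n-1)j&\text{if }3d<2j\leq4d.
\end{cases}
\]
If $2j=3d$, then $d$ is even, and $\cO_E(d)(-2Y)$ is trivial for exactly $t_2$ classes $[Y]$, where $t_2=\#E[2](\F_q)$.

Let $g_E$ be the sum of the coefficients of $G_E$ in degrees at most $2d$. Since $w_E(Y)=w(Y)-1$, we find, with $k=\lceil3d/2\rceil$, that
\begin{equation}\label{eq:gE}
Q^kg_E=\begin{cases}
\displaystyle-\sum_{i=0}^{2d-k}(q^{2i+1}-1)Q^{-i}v_{k+i}&\text{if $d$ is odd},\\[14pt]
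\displaystyle-(q-1)\,t_2\,u_{k-1}-\sum_{i=1}^{2d-k}(q^{2i}-1)Q^{-i}v_{k+i}&\text{if $d$ is even}.
\end{cases}
\end{equation}

For $2d<j\leq K$, Lemmas \ref{lem:curve} and \ref{lem:mobius}(1) show that the coefficient of $z^j$ in $G_E$ is $\lesssim q^{j/2-3d-(n-1)\min\{j,3d\}}$. This is at most $q^{-2nd}$ when $j\leq3d$, and at most $q^{K/2-3nd}$ otherwise. So these coefficients are negligible. Moreover
\[
\zeta_{\PP^n\smallsetminus E}(z/Q)^{-1}=\left(1-\frac{u_1z}{Q}+\frac{qz^2}{Q^2}\right)\prod_{i=1}^{n-1}(1-q^{-i}z)
\]
is a polynomial of degree $n+1\leq K-2d$. Up to a negligible error, the term of \eqref{eq:reduced} indexed by $E$ is therefore
\begin{equation}\label{eq:Xi}
Q^{-k}\,\Xi(E)\prod_{i=1}^{n-1}(1-q^{-i}),\qquad\text{where }\ \Xi(E)=\left(1-\frac{u_1}{Q}+\frac q{Q^2}\right)Q^kg_E .
\end{equation}

\subsection{The sum over cubics}
For a function $F$ of elliptic curves over $\F_q$, write $\langle F\rangle=\sum_EF(E)/\#\Aut(E,0)$, where the sum is over isomorphism classes. A given elliptic curve has $\#E(\F_q)\cdot\#\mathrm{PGL}_3(\F_q)$ embeddings in a given plane, and it has $\#E(\F_q)\cdot\#\Aut(E,0)$ automorphisms as a curve. The planes in $\PP^n$ form a Grassmannian of dimension $3n-6$. So by \eqref{eq:reduced} and \eqref{eq:Xi}, up to a negligible error,
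\begin{equation}\label{eq:final}
\pi_{n,d}(q)-\prod_{i=1}^{n+1}(1-q^{-i})=q^{3n+2}\,Q^{-k}\,\langle\Xi\rangle\,\bigl(1+O(q^{-1})\bigr).
\end{equation}

\begin{proof}[Proof of Theorem B]
Expand $\Xi$ as an integer combination of terms $q^bu_j$ and $q^bt_2u_j$, and give each such term the \emph{order} $b+(j+1)/2$. By \eqref{eq:ES}, terms with $j$ odd average to zero. A term with $j$ even has order in $\frac12+\Z$, and its average is $O(q^{\text{order}})$. It therefore suffices to find the terms of highest order with $j$ even.

Put $\eta=k/2+2$ if $d$ is odd and $\eta=k/2+1$ if $d$ is even. When $d$ is even, regard the first term of \eqref{eq:gE} as the summand with $i=0$. In the $i$th summand of \eqref{eq:gE}, the terms in $u_{k+i-1}$ have order at most $\eta-i(n-\frac32)$. The terms in $u_{k+i}$ and $u_{k+i-2}$ have order at most $\eta-i(n-\frac32)-\frac12$. Multiplication by $u_1/Q$ or $q/Q^2$ lowers the order by at least $n+\frac12$. Hence the terms of highest order with $j$ even are as follows.
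\begin{itemize}
\item If $d\equiv3\pmod4$, then $k$ is odd, and the term is $-q^2u_{k-1}$, from $i=0$.
\item If $d\equiv2\pmod4$, then $k$ is odd, and the term is $-q\,t_2u_{k-1}$, from $i=0$.
\item If $d\equiv1\pmod4$, then $k$ is even. The summand $i=0$ gives $qu_k+q^2u_{k-2}$. The summand $i=1$ gives $-q^{3-n}u_k$, which cancels $qu_k$ when $n=2$ and has lower order when $n\geq3$.
\item If $d\equiv0\pmod4$, then $k$ is even, and the term is $-q^{2-n}u_k$, from $i=1$.
\end{itemize}
In each case the order is the number $\lambda$ of Table \ref{tab}. All other terms with $j$ even have order at most $\lambda-1$. By \eqref{eq:ES}, we get $\langle\Xi\rangle=\Lambda(q)+O_{n,d}(q^{\lambda-1})$.

It remains to absorb the negligible error in \eqref{eq:final}. Put $\theta=3n+2-(n+1)k+\lambda$. Then $\theta$ differs from $-(\frac32n+\frac34)d$ by a bounded amount, while a negligible quantity is $O_{n,d}(q^{-(\frac32n+1)d+c})$. Since $c$ does not depend on $d$, this is $O_{n,d}(q^{\theta-1})$ once $d$ is large in terms of $n$.
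\end{proof}

\subsection{Odd weights}

\begin{proof}[Proof of Theorem A]
There are nonzero cusp forms for $\mathrm{SL}_2(\Z)$ in every even weight $w\geq16$. So for large $d$, the number $\pm\Lambda(q_0^r)$ is the sum of the $r$th powers of a nonempty multiset of complex numbers of absolute value $q_0^\lambda$. The mean of $|\Lambda(q_0^r)|^2q_0^{-2r\lambda}$ over $r$ is then positive.

By Theorem B, the difference $\pi_{n,d}(q)-\prod_{i=1}^{n+1}(1-q^{-i})$ is $O(q^\theta)$, but not $o(q^\theta)$, as $q$ runs over the powers of $q_0$. A nonzero rational function is asymptotic to a constant times an integer power of $q$, and $\theta\notin\Z$. So this difference does not agree with a rational function for all large powers of $q_0$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $N=\dim S_d$, and let $p$ be a sufficiently large prime. The coefficient of degree $w$ in the virtual Poincar\'e polynomial of $U_{n,d}$ is then the signed number of Frobenius eigenvalues of absolute value $p^{w/2}$ on $H_c^*$ in characteristic $p$ \cite{DelPoids}.

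By the trace formula, $\#U_{n,d}(\F_{p^r})$ is the signed sum of the $r$th powers of all the eigenvalues. Knowing this sum up to $O(p^{r(N+\theta-1)})$ determines the signed multiplicity of each eigenvalue of absolute value greater than $p^{N+\theta-1}$. By Theorem B, those of absolute value $p^{N+\theta}$ are the ones which come from $\Lambda$, and they all have the same sign. So the coefficient in the odd degree $2(N+\theta)$ is nonzero.

The virtual Poincar\'e polynomial of $U_{n,d}$ is the product of those of $\mathrm{GL}_{n+1}$ and of the quotient stack. The first factor is an even polynomial, so the second is not. The remaining assertions follow, since Hodge--Tate structures and powers of $\mathbb A^1$ have even weights.
\end{proof}

\appendix
\section{Background on bounded families and $L$-functions}\label{app}

\subsection{Bounded families}
Curves of bounded degree in $\PP^n$ in all characteristics, together with finite subsets of bounded size, are parametrized by a scheme of finite type over $\Z$. Consider sheaves built from their ideal sheaves by a bounded number of sums, products, intersections and quotients. After stratifying the parameter space, these form finitely many flat families; see \cite{Kle}. Serre vanishing and Riemann--Roch then give the following, with bounded constants.
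\begin{itemize}
\item[(B1)] The number of singular points of such a curve, the genus of its normalization and the degree of its conductor are bounded. The number of such curves over $\F_q$ is $\lesssim1$.
\item[(B2)] For such a sheaf $\cF$, we have $H^1(\PP^n,\cF(m))=0$ for $m\geq c$.
\item[(B3)] Let $\cF$ be such a sheaf on a curve, of rank $r_i$ on the component $\Gamma_i$. Let $\cL$ be a line bundle of degree $l_i$ on $\Gamma_i$. Then $h^0(\cF\otimes\cL)\leq\sum r_i\max\{l_i,0\}+c$. If all $l_i\geq c$, then $H^1(\cF\otimes\cL)=0$ and $h^0(\cF\otimes\cL)\geq\sum r_il_i-c$.
\end{itemize}
We also use the upper bound of Lang and Weil \cite[Lemma 1]{LW} in the following form.
\begin{itemize}
\item[(B4)] Let $W$ be a constructible subset of $S_d$, defined over $\Z$, whose fibre in characteristic $p$ has codimension at least $m$. Then the proportion of $S_d(\F_q)$ lying in $W$ is $O_W(q^{-m})$ for every power $q$ of $p$.
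\end{itemize}

\subsection{Ray class $L$-functions}\label{app:weil}
Let $X$ be a smooth projective geometrically connected curve of genus $\gamma$ over a finite field of order $q'$. Let $\chi$ be a ray class character of finite order modulo $\ff$. Define $L(\chi,z)$ by the Euler product over the points outside $\ff$.

If $\chi$ is trivial in degree zero, then $L(\chi,z)$ is the zeta function of $X\smallsetminus\ff$, with $z$ multiplied by a root of unity. Otherwise, by Weil's theorem \cite[Chapter 9]{Ros}, it is a polynomial with $2\gamma-2+\deg\ff_\chi$ zeros on $|z|=q'^{-1/2}$, where $\ff_\chi\leq\ff$ is the conductor of $\chi$. Its other zeros come from omitted Euler factors and lie on $|z|=1$. When $q'=q^r$ and degrees are measured over $\F_q$, the variable $z$ is replaced by $z^r$.

\subsection{Averages over elliptic curves}
Let $q$ be odd. For odd $j$, quadratic twisting gives $\langle u_j\rangle=\langle t_2u_j\rangle=0$. For even $j\geq2$, Deligne's description of the cohomology of modular curves \cite{DelMod}, applied to $\mathrm{SL}_2(\Z)$ and $\Gamma_0(2)$, gives
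\begin{equation}\label{eq:ES}
\langle u_j\rangle=-\tau_{j+2}(q)+O(1),\qquad
\langle t_2u_j\rangle=-\tau_{j+2}(q)-\tau^{(2)}_{j+2}(q)+O(1).
\end{equation}

\end{document}
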